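\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{mathptmx}
\usepackage{enumerate}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{knownthm}[thm]{Theorem}
\newtheorem{ques}{Question}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\B{\mathcal B}
\def\P{\mathcal P}
\newcommand{\CC}{\mathcal C}
\newcommand{\Folner}{F\o lner}
\DeclareMathOperator{\ms}{ms}

\begin{document}
\title[Monochromatic squares and progressions]{Monochromatic squares and progressions in compact and amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every finite group $G$, every $r$-coloring of $G\times G$ has at least $c_r|G|^3$ monochromatic squares
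$$
(x,y),\quad(gx,y),\quad(x,gy),\quad(gx,gy),
$$
and every $r$-coloring of $G$ has at least $c_r|G|^2$ monochromatic progressions $x,gx,g^2x$. The constant $c_r>0$ depends only on $r$, and the same bounds hold for Haar measure on compact metrizable groups. This settles the coloring form of Austin's question on na\"\i ve corners. It follows that every measurable $r$-coloring of a compact group has a monochromatic symmetric subset of measure at least $c_r$, which answers a question in the problem list of Banakh and Protasov. Both counts come from a recurrence theorem for finite partitions, in which the triangular configuration of commuting actions is enlarged by one point. That theorem also holds for every countable amenable group. It yields simultaneous topological recurrence for two commuting actions, a Roth theorem for open sets in minimal systems, and dense sets $B$ with $BB\subseteq DD^{-1}$ for every syndetic set $D$.
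\end{abstract}

\maketitle

\section{Introduction}

The theorems of van der Waerden and Gallai find monochromatic progressions and grids in finite colorings of $\Z$ and $\Z^2$. Furstenberg and Weiss~\cite{FW} recast them as simultaneous recurrence for commuting homeomorphisms. An averaging argument shows that a fixed proportion of all such configurations must be monochromatic; see Frankl, Graham and R\"odl~\cite{FGR}. We study two of these configurations, the three-term progression and the square, with the common difference taken from a nonabelian group. We ask whether a fixed proportion of them is still monochromatic.

The existence of one nontrivial configuration in a large finite group follows by restricting to the cosets of a large abelian subgroup~\cite[Theorem~A]{AustinAS}. That subgroup may be a negligible part of the group, so this argument gives no positive proportion. For nilpotent groups one can use the polynomial recurrence theorems of Leibman~\cite{Leibman} and of Bergelson and Leibman~\cite{BL2003}.

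Without structural hypotheses on the group, the theory has been developed for triangular configurations, such as $(x,y),(gx,y),(gx,gy)$. Bergelson and Hindman~\cite{BH} studied them in topological dynamics. Bergelson, McCutcheon and Zhang~\cite{BMZ} proved the corresponding Roth theorem for amenable groups, and Austin extended it to any number of actions.

\begin{knownthm}[{\cite[Theorem~B]{AustinAm}}]\label{thm:austin}
For commuting measure-preserving actions $R^1,\ldots,R^\ell$ of a countable amenable group on a standard probability space $(Y,\eta)$, a set $A$ with $\eta(A)>0$ and a left \Folner{} sequence $(F_n)$,
$$
\lim_{n\to\infty}\frac1{|F_n|}\sum_{g\in F_n}
\eta\Bigl(\bigcap_{i=1}^\ell(R^1_g\cdots R^i_g)^{-1}A\Bigr)>0.
$$
\end{knownthm}

In finite groups, triangular configurations are counted by the graph and hypergraph removal lemmas; see Solymosi~\cite{Solymosi} and Bergelson and Tao~\cite{BT}. Sanders~\cite{Sanders} used this count to find monochromatic sets $\{x,y,xy,yx\}$ with $xy\ne yx$.

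The progression $x,gx,g^2x$ and the \emph{na\"\i ve corner} $(x,y),(gx,y),(x,gy)$ are not triangular. For quasirandom groups, progressions were counted by Tao~\cite{TaoMix}, Peluse~\cite{Peluse}, and Bhangale, Harsha and Roy~\cite{BHR}, and na\"\i ve corners by Austin~\cite{AustinAS}. Austin asked for a bound valid in all compact groups. We write $\lambda$ for normalized Haar measure.

\begin{ques}[Austin {\cite[Section~1]{AustinAS}}]\label{ques:austin}
Given $\delta>0$, is there $c>0$ such that
$$
\lambda\{(x,y,g)\in G^3:(x,y),(gx,y),(x,gy)\in E\}\geq c
$$
for every compact metrizable group $G$ and every Borel set $E\subseteq G\times G$ with $\lambda(E)\geq\delta$?
\end{ques}

The two outer terms of a progression already lead to an open problem. A set $S\subseteq G$ is \emph{symmetric} if $S=yS^{-1}y$ for some $y\in G$. For a compact group $G$, let $\ms(G,r)$ be the supremum of the numbers $\varepsilon$ such that every measurable $r$-coloring has a monochromatic symmetric set of measure at least $\varepsilon$. It is known that $\ms(G,r)\geq r^{-2}$ for abelian groups and for groups of odd order, and that $\ms(G,r)\geq2^{-\dim G}r^{-2}$ for connected groups. On the other hand, $\ms(Q_8,2)=1/8$ for the quaternion group. These results are surveyed in \cite[Sections~4 and~5]{BP}, together with the following question.

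\begin{ques}[Banakh--Protasov {\cite[Question~4.4]{BP}}]\label{ques:bp}
Given $\varepsilon>0$ and $r>1$, is there a finite group $G$ with $\ms(G,r)<\varepsilon$?
\end{ques}

A closely related quantity is the \Folner{} mean $\delta_A$ of $\mu(A\cap T_{g^2}A)$ for a measure-preserving action of a countable amenable group. Bergelson and Rodr\'iguez-Mart\'in~\cite{BRM} proved its positivity for finitely generated nilpotent groups and asked about the general case. Luo~\cite{Luo} showed that the mean always exists, and that it is positive for finitely generated groups, for virtually FC groups, and whenever $\mu(A)>1/3$. Luo's bound $\delta_A\geq\mu(A)(3\mu(A)-1)/2$ answers Question~\ref{ques:bp} for $r=2$. It gives no information on three or more color classes of equal size.

We answer Question~\ref{ques:bp} negatively for every $r$. We also prove the coloring form of Question~\ref{ques:austin}, with the corner completed to a square.

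\begin{thm}\label{thm:groups}
For every $r\geq1$ there is $c_r>0$ such that the following statements hold for every compact metrizable group $G$, and in particular for every finite group.
\begin{enumerate}[\rm(i)]
\item For every Borel $r$-coloring of $G\times G$,
$$
\lambda\{(x,y,g):(x,y),(gx,y),(x,gy),(gx,gy)\text{ have the same color}\}\geq c_r.
$$
\item For every Borel $r$-coloring of $G$,
$$
\lambda\{(x,g):x,gx,g^2x\text{ have the same color}\}\geq c_r.
$$
\end{enumerate}
Moreover, $\ms(G,r)\geq c_r$ for every compact group $G$.
\end{thm}

The square and the progression are instances of one configuration. Given commuting actions $T^1,\ldots,T^m$ of $G$ on a set $X$, put $U^j_g=T^1_g\cdots T^j_g$, with $U^0_g$ the identity. Fix $0\leq s\leq m-1$ and define
\begin{equation}\label{eq:config}
\CC_g(x)=\{U^0_gx,\ldots,U^m_gx,\ T^{s+1}_gU^b_gx\},
\qquad
b=\begin{cases}s-1,&s\geq1,\\ m,&s=0.\end{cases}
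\end{equation}
The first $m+1$ points form the triangular configuration. Their exponent vectors are the vertices of a simplex in the standard triangulation of $\Z^m$, and the last point completes the adjacent simplex opposite vertex $s$. For $m=1$, $s=0$ we obtain $\{x,T^1_gx,T^1_{g^2}x\}$. For $m=2$, $s=1$ we obtain $\{x,T^1_gx,T^2_gx,T^1_gT^2_gx\}$.

\begin{thm}\label{thm:main}
Suppose that $T^1,\ldots,T^m$ are commuting measure-preserving actions of $G$ on a probability space $(X,\B,\mu)$ and that $X=A_1\cup\cdots\cup A_r$ is a measurable partition. Fix $0\leq s\leq m-1$ and put
$$
\Phi(g)=\sum_{\kappa=1}^r\mu\{x:\CC_g(x)\subseteq A_\kappa\}.
$$
\begin{enumerate}[\rm(i)]
\item If $G$ is compact metrizable, then $\int_G\Phi\,d\lambda\geq c(m,r)$, where $c(m,r)>0$ depends only on $m$ and $r$.
\item If $G$ is countable amenable, there is $c>0$ such that
$$
\liminf_{n\to\infty}\frac1{|F_n|}\sum_{g\in F_n}\Phi(g)\geq c
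$$
for every two-sided \Folner{} sequence $(F_n)$. Here $\mu$ may be merely finitely additive on an invariant algebra $\B$.
\end{enumerate}
\end{thm}

Part~(ii) gives amenable versions of Theorem~\ref{thm:groups} (Corollary~\ref{cor:amenable}) and a multiple Birkhoff theorem for two commuting actions (Corollary~\ref{cor:birkhoff}). It also shows that $\delta_A>0$ for some cell of every finite partition and for every nonempty open set in a minimal system, with no condition on the amenable group. The resulting product sets are described in Corollary~\ref{cor:products}.

Our theorems concern partitions, and Question~\ref{ques:austin} for a single dense set is not settled here. Example~\ref{ex:graphs} shows that a positive answer would also answer a question of Alon on graph-codes. The constants $c(m,r)$ come from repeated use of hypergraph removal and are very small. The constant in Theorem~\ref{thm:main}(ii) may depend on the actions and the partition.

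The proof follows the color-focusing scheme of van der Waerden's theorem, in the form also used for polynomial configurations by Bergelson and Leibman~\cite{BL1996} and Walters~\cite{Walters}. One builds fans of monochromatic simplices with a common focus, and adds a simplex by combining modified copies of a fan. In an abelian group these copies are translates. In a nonabelian group each simplex requires a different modification. We write the differences in a fan as the initial products $d_1,d_1d_2,\ldots,d_1\cdots d_k$ and find that the required modifications conjugate the letters $d_i$ one after another (Lemma~\ref{lem:identity}). Conjugations of different letters are commuting actions, so the required copies form a triangular configuration \emph{in the space of fans}, where triangular recurrence applies. Section~\ref{sec:prelim} prepares that recurrence statement and Section~\ref{sec:proof} proves Theorem~\ref{thm:main}. Sections~\ref{sec:groups} and~\ref{sec:recurrence} give the applications, and Section~\ref{sec:examples} contains two examples.

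\section{Preliminaries}\label{sec:prelim}

All actions are left actions. Two actions $T,S$ commute if $T_gS_h=S_hT_g$ for all $g,h$; in that case $g\mapsto T_gS_g$ is again an action. Actions of compact groups are assumed jointly measurable. A sequence $(F_n)$ of nonempty finite subsets of a countable group is left \Folner{} if $|hF_n\triangle F_n|=o(|F_n|)$ for every $h$, right \Folner{} if $|F_nh\triangle F_n|=o(|F_n|)$ for every $h$, and two-sided if both hold. Every countable amenable group has a two-sided \Folner{} sequence.

We treat two cases together. In the \emph{compact case}, $G$ is compact metrizable and $M\varphi=\int_G\varphi\,d\lambda$. In the \emph{amenable case}, $G$ is countable amenable and
$$
M\varphi=\lim_{n\to\mathcal U}\frac1{|F_n|}\sum_{g\in F_n}\varphi(g)
$$
for a two-sided \Folner{} sequence $(F_n)$ and a nonprincipal ultrafilter $\mathcal U$. In both cases $M$ is a mean invariant under left and right translations. We write $M_g$ when the variable must be displayed.

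Finitely additive systems are handled by the usual correspondence principle.

\begin{lem}\label{lem:model}
Suppose that a countable group $\Gamma$ acts on $\Omega$ and preserves a finitely additive probability $\nu$ on an invariant algebra containing $E$. There are a measure-preserving action of $\Gamma$ on a standard probability space $(Y,\eta)$ and a measurable set $A$ such that
$$
\eta(\gamma_1^{-1}A\cap\cdots\cap\gamma_n^{-1}A)
=\nu(\gamma_1^{-1}E\cap\cdots\cap\gamma_n^{-1}E)
\qquad(\gamma_1,\ldots,\gamma_n\in\Gamma).
$$
\end{lem}

\begin{proof}
Take $Y=\{0,1\}^\Gamma$ with $(\gamma\xi)(\gamma')=\xi(\gamma'\gamma)$, and $A=\{\xi:\xi(e)=1\}$. The map $\omega\mapsto(1_E(\gamma\omega))_{\gamma\in\Gamma}$ is equivariant. It carries $\nu$ to an invariant finitely additive probability on the clopen sets, which extends to a Borel probability by compactness.
\end{proof}

Given sets $H_0,\ldots,H_\ell\subseteq Z^\ell$, call $z=(z_0,\ldots,z_\ell)\in Z^{\ell+1}$ a \emph{clique} if $z_{-i}\in H_i$ for every $i$, where $z_{-i}$ omits the coordinate $z_i$. The hypergraph removal lemma~\cite{Gowers,NRS,RS,TaoRem} states that for all $\ell\geq1$ and $\varepsilon>0$ there is $\gamma_0(\ell,\varepsilon)>0$ with the following property. If $Z$ is finite and there are fewer than $\gamma_0|Z|^{\ell+1}$ cliques, then all cliques can be destroyed by deleting at most $\varepsilon|Z|^\ell$ elements from each $H_i$. We need its standard measurable form.

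\begin{lem}\label{lem:removal}
For $\ell\geq1$ and $\varepsilon>0$ there is $\gamma(\ell,\varepsilon)>0$ with the following property. If $(Z,\lambda)$ is a standard probability space and the cliques of measurable sets $H_0,\ldots,H_\ell\subseteq Z^\ell$ have measure less than $\gamma(\ell,\varepsilon)$, then there are measurable sets $H_i'$ with $\lambda^\ell(H_i\setminus H_i')\leq\varepsilon$ that have no clique.
\end{lem}

\begin{proof}
Put $\varepsilon'=\varepsilon/(4\ell+4)$ and $\gamma=\gamma_0(\ell,\varepsilon')/4$. For a finite partition $\P$ of $Z$ into sets of positive measure, let $\widetilde H_i$ be the union of the cells of $\P^\ell$ in which $H_i$ has relative measure greater than $1-1/(2\ell+2)$. By martingale convergence, we can choose $\P$ with $\lambda^\ell(H_i\setminus\widetilde H_i)\leq\varepsilon/2$ for all $i$. If a cell of $\P^{\ell+1}$ consists of cliques of $(\widetilde H_i)$, at least half of it consists of cliques of $(H_i)$. Thus the cliques of $(\widetilde H_i)$ have measure less than $2\gamma$.

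Replace the cells of $\P$ by disjoint nonempty finite sets, with proportions so close to their measures that each cell of $\P^\ell$ or $\P^{\ell+1}$ changes its weight by a factor between $1/2$ and $2$. The resulting finite system has clique density less than $\gamma_0(\ell,\varepsilon')$. Apply the finite removal lemma, and form $H_i'$ by discarding from $\widetilde H_i$ each cell that loses at least the proportion $1/(\ell+1)$ of its elements. The discarded cells have measure at most $2(\ell+1)\varepsilon'=\varepsilon/2$. If the remaining cells formed a clique, the union bound would leave a clique in the finite system after the deletions.
\end{proof}

The next lemma is the only recurrence input. In the compact case we follow the removal argument used for finite groups in \cite{Solymosi,BT}.

\begin{lem}\label{lem:triangular}
Suppose that $R^1,\ldots,R^\ell$ are commuting measure-preserving actions of $G$ on a probability space $(\Omega,\nu)$, where $\nu$ may be finitely additive in the amenable case. Write $W^i_a=R^1_a\cdots R^i_a$ for $0\leq i\leq\ell$. If $\nu(E)\geq\delta>0$, then
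$$
M_a\,\nu\Bigl(\bigcap_{i=0}^\ell(W^i_a)^{-1}E\Bigr)>0.
$$
In the compact case, the left side is at least a constant $\theta(\ell,\delta)>0$ that depends only on $\ell$ and $\delta$.
\end{lem}

\begin{proof}
In the amenable case, apply Lemma~\ref{lem:model} with $\Gamma=G^\ell$, and then apply Theorem~\ref{thm:austin} to the trivial action followed by $R^1,\ldots,R^\ell$.

In the compact case, first consider a Borel set $A\subseteq G^\ell$ with $\lambda(A)\geq\delta/2$. The substitution
$$
a=z_0z_1\cdots z_\ell,\qquad x_j=(z_j\cdots z_\ell)^{-1}\quad(1\leq j\leq\ell)
$$
is a bijection of $G^{\ell+1}$ preserving Haar measure, and $ax_j=z_0\cdots z_{j-1}$. Hence the point
$$
x^{(i)}=(ax_1,\ldots,ax_i,x_{i+1},\ldots,x_\ell)
$$
equals $\pi_i(z_{-i})$ for a bijection $\pi_i$ of $G^\ell$ preserving Haar measure. Put $H_i=\pi_i^{-1}A$ and $\varepsilon=\delta/(2\ell+4)$. Suppose that the cliques have measure less than $\gamma(\ell,\varepsilon)$, and take $H_i'$ from Lemma~\ref{lem:removal}. For each $x\in A$, the tuple $z$ corresponding to $x$ and $a=e$ is a clique of $(H_i)$ with $z_{-i}=\pi_i^{-1}(x)$. Therefore
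$$
A\subseteq\bigcup_{i=0}^\ell\pi_i(H_i\setminus H_i'),
\qquad \lambda(A)\leq(\ell+1)\varepsilon<\delta/2,
$$
a contradiction. We conclude that
\begin{equation}\label{eq:corners}
\lambda\{(a,x):x^{(0)},\ldots,x^{(\ell)}\in A\}\geq\gamma(\ell,\varepsilon).
\end{equation}

Now write $R_x=R^1_{x_1}\cdots R^\ell_{x_\ell}$ and $A_\omega=\{x\in G^\ell:R_x\omega\in E\}$. Since $\int\lambda(A_\omega)\,d\nu=\nu(E)$, we have $\lambda(A_\omega)\geq\delta/2$ on a set of measure at least $\delta/2$. Apply \eqref{eq:corners} to these sets and integrate over $\omega$. As $R_{x^{(i)}}=W^i_aR_x$ and $R_x$ preserves $\nu$, the assertion follows with $\theta(\ell,\delta)=\delta\gamma(\ell,\varepsilon)/2$.
\end{proof}

\section{Adjacent simplices}\label{sec:proof}

Keep the notation of Theorem~\ref{thm:main} and \eqref{eq:config}, and abbreviate $T=T^{s+1}$. For $k\geq0$, a \emph{fan} of length $k$ is an element
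$$
\omega=(x,d_1,\ldots,d_k)\in\Omega_k=X\times G^k.
$$
For $0\leq i\leq k$, put $u_i=d_1\cdots d_i$ and $v_i=d_{i+1}\cdots d_k$, with empty products equal to $e$. The \emph{focus} of the fan and the vertices of its $i$th simplex are
$$
p(\omega)=T_{d_1\cdots d_k}x,\qquad
y_{ij}(\omega)=U^j_{u_i}(U^b_{u_i})^{-1}T_{v_i}x\quad(0\leq j\leq m).
$$
The zeroth simplex is degenerate: $y_{0j}=p$ for all $j$. Since $T_{u_i}T_{v_i}x=p(\omega)$, each simplex together with the focus is a configuration of the required form:
\begin{equation}\label{eq:fan-config}
\CC_{u_i}\bigl((U^b_{u_i})^{-1}T_{v_i}x\bigr)
=\{y_{i0}(\omega),\ldots,y_{im}(\omega),p(\omega)\}.
\end{equation}

In the compact case, give $\Omega_k$ the product $\sigma$-algebra. In the amenable case, use the algebra of sets whose sections in $X$ all belong to $\B$. Define
$$
\nu_k(E)=M_{d_1}\cdots M_{d_k}\,\mu\{x:(x,d_1,\ldots,d_k)\in E\},
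$$
where the mean over $d_k$ is taken first and the mean over $d_1$ last. This is the product measure in the compact case and a finitely additive probability in the amenable case. We lengthen a fan by inserting a new first letter:
$$
\omega^a=(x,a,d_1,\ldots,d_k).
$$
With this order of the variables,
\begin{equation}\label{eq:fubini}
\nu_{k+1}(D)=M_a\,\nu_k\{\omega:\omega^a\in D\}.
\end{equation}

Let each $T^j$ act on the coordinate $x$ of $\Omega_k$. For $1\leq l\leq k$, let $C^l_a$ replace $d_l$ by $ad_la^{-1}$ and fix the other coordinates. These $m+k$ actions commute. They preserve $\nu_k$ because $\mu$ is invariant and $M$ is invariant under translations on both sides. Arrange them in the order
\begin{equation}\label{eq:order}
T^1,\ldots,T^s,\ C^1,\ldots,C^k,\ T^{s+1},\ldots,T^m.
\end{equation}
The initial products of this list, including the empty product, are the actions
$$
W^{j,l}_a\omega=(U^j_ax,\ ad_1a^{-1},\ldots,ad_la^{-1},\ d_{l+1},\ldots,d_k)
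$$
with $(j,l)$ in the index set
$$
\Lambda=\{(j,0):0\leq j<s\}\cup\{(s,l):0\leq l\leq k\}\cup\{(j,k):s<j\leq m\}.
$$
Define $\beta\in\Lambda$ by $\beta=(s-1,0)$ if $s\geq1$ and $\beta=(m,k)$ if $s=0$. Its first entry is $b$ in both cases.

\begin{lem}\label{lem:identity}
For $0\leq i\leq k$ and $0\leq j\leq m$, put $l=0$ if $j<s$, put $l=i$ if $j=s$, and put $l=k$ if $j>s$. Then $(j,l)\in\Lambda$, and
$$
y_{i+1,j}(\omega^a)=y_{ij}\bigl(W^{j,l}_a(W^\beta_a)^{-1}\omega\bigr)
\qquad(\omega\in\Omega_k,\ a\in G).
$$
\end{lem}

\begin{proof}
Write $u=u_i$ and $v=v_i$ for the products belonging to $\omega$. Write $x',u',v'$ for the corresponding data of $\omega'=W^{j,l}_a(W^\beta_a)^{-1}\omega$. By definition,
$$
y_{i+1,j}(\omega^a)=U^j_{au}(U^b_{au})^{-1}T_vx,
\qquad
y_{ij}(\omega')=U^j_{u'}(U^b_{u'})^{-1}T_{v'}x'.
$$
In each of the four cases below, $V$ is a product of some of the given actions, and hence is an action. If $T$ is not among its factors, then $V$ commutes with $T$. If $T$ is among them, then
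\begin{equation}\label{eq:normalize}
V_gT_h=T_{ghg^{-1}}V_g\qquad(g,h\in G).
\end{equation}

\emph{Case 1: $j<s$, or $s=0<j$.} Here $j\leq b$ and $U^j_g(U^b_g)^{-1}=V_g^{-1}$ for $V=T^{j+1}\cdots T^b$, which commutes with $T$. We have $x'=V_a^{-1}x$, $u'=u$ and $v'=v$. Thus
$$
y_{ij}(\omega')=V_u^{-1}T_vV_a^{-1}x=V_{au}^{-1}T_vx.
$$

\emph{Case 2: $j=s\geq1$.} Here $U^j_g(U^b_g)^{-1}=V_g$ for $V=T^s$, which commutes with $T$. We have $x'=V_ax$, $u'=aua^{-1}$ and $v'=v$. Thus
$$
y_{ij}(\omega')=V_{aua^{-1}}T_vV_ax=V_{au}T_vx.
$$

\emph{Case 3: $j>s\geq1$.} Here $U^j_g(U^b_g)^{-1}=V_g$ for $V=T^s\cdots T^j$. We have $x'=V_ax$, $u'=aua^{-1}$ and $v'=ava^{-1}$. By \eqref{eq:normalize},
$$
y_{ij}(\omega')=V_{aua^{-1}}T_{ava^{-1}}V_ax=V_{aua^{-1}}V_aT_vx=V_{au}T_vx.
$$

\emph{Case 4: $j=s=0$.} Here $U^j_g(U^b_g)^{-1}=V_g^{-1}$ for $V=U^m$. We have $x'=V_a^{-1}x$, $u'=u$ and $v'=a^{-1}va$. By \eqref{eq:normalize},
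$$
y_{ij}(\omega')=V_u^{-1}T_{a^{-1}va}V_a^{-1}x=V_u^{-1}V_a^{-1}T_vx=V_{au}^{-1}T_vx.
$$
In each case the final expression equals $y_{i+1,j}(\omega^a)$.
\end{proof}

\begin{lem}\label{lem:fans}
There are colors $\kappa_0,\kappa_1,\ldots\in\{1,\ldots,r\}$ such that each set
$$
E_k=\{\omega\in\Omega_k:y_{ij}(\omega)\in A_{\kappa_{k-i}}
\text{ for all }0\leq i\leq k,\ 0\leq j\leq m\}
$$
satisfies $\nu_k(E_k)>0$. In the compact case, $\nu_k(E_k)\geq\delta_k$, where
$$
\delta_0=1/r,\qquad \delta_{k+1}=\theta(m+k,\delta_k)/r.
$$
\end{lem}

\begin{proof}
Choose $\kappa_0$ with $\mu(A_{\kappa_0})\geq1/r$; then $E_0=A_{\kappa_0}$. Suppose that $\kappa_0,\ldots,\kappa_k$ have been chosen, and define
$$
D=\{\omega^a:W^t_a(W^\beta_a)^{-1}\omega\in E_k\text{ for all }t\in\Lambda\}
\subseteq\Omega_{k+1}.
$$
Equation~\eqref{eq:fubini} and invariance of $\nu_k$ under $W^\beta_a$ give
$$
\nu_{k+1}(D)=M_a\,\nu_k\Bigl(\bigcap_{t\in\Lambda}(W^t_a)^{-1}E_k\Bigr).
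$$
Lemma~\ref{lem:triangular}, applied to the actions \eqref{eq:order}, shows that this number is positive. In the compact case it is at least $\theta(m+k,\delta_k)$.

For $\omega^a\in D$, Lemma~\ref{lem:identity} gives
$$
y_{i+1,j}(\omega^a)\in A_{\kappa_{k-i}}\qquad(0\leq i\leq k,\ 0\leq j\leq m).
$$
These are all the conditions defining $E_{k+1}$ except the one on the focus. Choose $\kappa_{k+1}$ so that the focus lies in $A_{\kappa_{k+1}}$ on a subset of $D$ of measure at least $\nu_{k+1}(D)/r$. This subset is contained in $E_{k+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Two of the colors $\kappa_0,\ldots,\kappa_r$ coincide, so $\kappa_{k-i}=\kappa_k$ for some $1\leq i\leq k\leq r$. For every fan in $E_k$, the configuration \eqref{eq:fan-config} is then contained in $A_{\kappa_k}$. For fixed $d_1,\ldots,d_k$, the map $x\mapsto(U^b_{u_i})^{-1}T_{v_i}x$ preserves $\mu$. Hence
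$$
\mu\{x:(x,d_1,\ldots,d_k)\in E_k\}\leq\Phi(d_1\cdots d_i).
$$
Apply the iterated mean. The right side does not involve $d_{i+1},\ldots,d_k$, and its mean over $d_i$ equals $M\Phi$ by left invariance. Therefore
\begin{equation}\label{eq:positive-mean}
M\Phi\geq\nu_k(E_k)>0.
\end{equation}
In the compact case this proves (i), with $c(m,r)=\min_{k\leq r}\delta_k$.

In the amenable case, choose $\mathcal U$ so that $M\Phi$ is the lower limit of the averages of $\Phi$ over $F_n$. By \eqref{eq:positive-mean}, this lower limit is positive for every two-sided \Folner{} sequence. Suppose that these lower limits have infimum zero. For each $n$, we can then choose a finite set on which $\Phi$ has average below $1/n$, and whose left and right \Folner{} ratios are below $1/n$ for the first $n$ elements in an enumeration of $G$. These sets form a two-sided \Folner{} sequence along which the averages tend to zero, a contradiction. This proves (ii).
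\end{proof}

\section{Squares, progressions and symmetric sets}\label{sec:groups}

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
Put $c_r=\min\{c(1,r),c(2,r)\}$. For (i), apply Theorem~\ref{thm:main}(i) with $m=2$ and $s=1$ to
$$
X=G\times G,\qquad T^1_g(x,y)=(gx,y),\qquad T^2_g(x,y)=(x,gy).
$$
For (ii), apply it with $m=1$ and $s=0$ to left translation on $X=G$.

The substitution $y=gx$ preserves Haar measure on $G^2$ and turns the progression into $x,y,yx^{-1}y$. By (ii) and Fubini's theorem, there is $y\in G$ whose color class $A$ satisfies
$$
\lambda(A\cap yA^{-1}y)\geq c_r.
$$
The set $A\cap yA^{-1}y$ is symmetric, so $\ms(G,r)\geq c_r$ for metrizable $G$. On an arbitrary compact group, a finite Haar measurable coloring agrees almost everywhere with a Borel coloring pulled back from a metrizable quotient. Each map $x\mapsto yx^{-1}y$ preserves Haar measure, so a change on a null set does not alter $\lambda(A\cap yA^{-1}y)$. The bound therefore passes from the quotient to $G$.
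\end{proof}

Right translations of $G\times G$ carry squares to squares. Thus Question~\ref{ques:austin} has a positive answer, with $c=c_r/r$, for every set $E$ such that $r$ right translates of $E$ cover $G\times G$.

\begin{cor}\label{cor:amenable}
Let $(F_n)$ be a two-sided \Folner{} sequence in a countable amenable group $G$, and fix finite colorings of $G\times G$ and of $G$. There is $c>0$ such that the following statements hold for all sufficiently large $n$.
\begin{enumerate}[\rm(i)]
\item For some $(x,y)\in G\times G$, the square $(x,y),(gx,y),(x,gy),(gx,gy)$ is monochromatic for at least $c|F_n|$ elements $g\in F_n$.
\item For some $y\in G$, the progression $g^{-1}y,y,gy$ is monochromatic for at least $c|F_n|$ elements $g\in F_n$.
\end{enumerate}
\end{cor}

\begin{proof}
Use the actions from the preceding proof, with $\mu$ a left invariant finitely additive probability on all subsets of $G\times G$ or of $G$. In the second case, invariance gives
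$$
\Phi(g)=\mu\{y:g^{-1}y,y,gy\text{ have the same color}\}.
$$
In both cases, $\sum_{g\in F_n}\Phi(g)$ is the $\mu$-mean of the number of suitable $g\in F_n$, viewed as a function of the base point. This function attains a value at least as large as its mean, so Theorem~\ref{thm:main}(ii) applies.
\end{proof}

Protasov asked whether every finite coloring of an infinite group has arbitrarily large finite monochromatic symmetric subsets \cite[Problem~1.6]{BP}. This is known for abelian and locally finite groups~\cite{BP}, and Gryshko~\cite{Gryshko} proved it for two colors in every group. Corollary~\ref{cor:amenable} treats all amenable groups, and a direct argument treats most of the others.

\begin{prop}\label{prop:protasov}
Suppose that an infinite group $G$ is amenable, or is not a torsion group, or has infinitely many involutions, or has no involution. Then every finite coloring of $G$ has arbitrarily large finite monochromatic symmetric subsets.
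\end{prop}

\begin{proof}
In the first two cases, $G$ has a countably infinite amenable subgroup. Apply Corollary~\ref{cor:amenable}(ii) to it, and note that the elements $g^{\pm1}y$ obtained there form a symmetric set. In the third case, every set of involutions is symmetric. We may therefore assume that all elements have odd order, so that every element is a square.

We show by induction on $k$ that every finite coloring $\chi$ admits $g\in G$ and distinct $h_1,\ldots,h_k$ with $\chi(gh_i)=\chi(gh_i^{-1})$. This suffices, since an $r$-coloring gives the same color to at least $k/r$ of these pairs. The case $k=0$ is trivial. Assume the assertion for $k$ and fix an $r$-coloring $\chi$. By compactness, there is a finite $Y\subseteq G$ such that, for every $r$-coloring, the points $g$ and $gh_i^{\pm1}$ can be chosen in $Y$.

The function $z\mapsto(\chi(yz))_{y\in Y}$ is constant on an infinite set. Choose $z_-,z_+$ in this set such that $z_+z_-^{-1}$ is not the square of an element of $Y^{-1}Y$. Take $h$ with $h^2=z_-^{-1}z_+$ and put $f=z_-h$. Then $z_\pm=fh^{\pm1}$ and $fhf^{-1}\notin Y^{-1}Y$. The induction hypothesis for $y\mapsto\chi(yf)$ gives $g\in Y$ and $h_1,\ldots,h_k\in Y^{-1}Y$. The center $gf$ and the distinct elements
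$$
f^{-1}h_1f,\ \ldots,\ f^{-1}h_kf,\ h
$$
prove the assertion for $k+1$.
\end{proof}

The proposition does not cover nonamenable torsion groups with a finite, nonzero number of involutions, and we leave that case open.

\section{Recurrence and product sets}\label{sec:recurrence}

In this section $G$ is a countable amenable group.

\begin{cor}\label{cor:birkhoff}
For commuting actions $T,S$ of $G$ by homeomorphisms of a nonempty compact metric space $X$ and every $\varepsilon>0$, the set
$$
\{g\in G:\operatorname{diam}\{x,T_gx,S_gx,T_gS_gx\}<\varepsilon\text{ for some }x\in X\}
$$
has positive lower density along every two-sided \Folner{} sequence.
\end{cor}

\begin{proof}
Amenability of $G\times G$ gives a Borel probability invariant under both actions. Apply Theorem~\ref{thm:main}(ii), with $m=2$ and $s=1$, to a finite Borel partition into sets of diameter less than $\varepsilon$. The indicator function of the displayed set dominates $\Phi$.
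\end{proof}

\begin{cor}\label{cor:minimal}
Suppose that $T$ is a measure-preserving action of $G$ on $(X,\B,\mu)$ and that finitely many translates of $A\in\B$ cover $X$. Then
$$
\liminf_{n\to\infty}\frac1{|F_n|}\sum_{g\in F_n}
\mu(A\cap T_g^{-1}A\cap T_{g^2}^{-1}A)>0
$$
for every two-sided \Folner{} sequence. In particular, this holds for every nonempty open set in a minimal compact system and every invariant probability.
\end{cor}

\begin{proof}
Denote the summand by $\psi(g)$. Choose a finite set $K$ with $X=\bigcup_{h\in K}T_hA$, and a partition subordinate to this cover. For $m=1$ and $s=0$,
$$
\Phi(g)\leq\sum_{h\in K}\psi(h^{-1}gh).
$$
Conjugating the argument of $\psi$ changes its averages along a two-sided \Folner{} sequence by $o(1)$. The conclusion follows from Theorem~\ref{thm:main}(ii).
\end{proof}

Bergelson and Rodr\'iguez-Mart\'in~\cite[Theorem~1.24]{BRM} passed from positivity of $\delta_A$ to product sets, using the intersectivity argument of Bergelson~\cite{Bergelson}. We combine their argument with the following consequence of \cite[Theorem~1.3]{Luo}: for every measure-preserving action of $G$ and every measurable set $A$, the averages of $\mu(A\cap T_{g^2}A)$ converge to the same number $\delta_A$ along all left and right \Folner{} sequences.

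\begin{cor}\label{cor:products}
Every finite partition of $G$ has a cell $D$ with the following property: for every left or right \Folner{} sequence $(F_n)$, there is $B\subseteq G$ with
$$
\limsup_{n\to\infty}\frac{|B\cap F_n|}{|F_n|}>0,\qquad BB\subseteq DD^{-1}.
$$
The same property holds for every $D\subseteq G$ such that $KDK=G$ for some finite set $K$.
\end{cor}

\begin{proof}
Take a finitely additive probability $\mu$ on $G$ invariant under left and right translations. For $C\subseteq G$, put $\psi_C(g)=\mu(C\cap g^2C)$. By Lemma~\ref{lem:model} and the convergence result just quoted, the averages of $\psi_C$ have a common limit $\delta(C)$ along all left and right \Folner{} sequences.

For a partition subordinate to a finite cover $C_1,\ldots,C_r$ of $G$, the function $\Phi$ for progressions satisfies $\Phi\leq\sum_i\psi_{C_i}$. Theorem~\ref{thm:main}(ii) gives $\delta(C_i)>0$ for some $i$. Also $\psi_{hCh'}(g)=\psi_C(h^{-1}gh)$, so averaging along a two-sided sequence gives $\delta(hCh')=\delta(C)$. In both situations of the statement we therefore obtain $\delta(D)>0$.

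Let $(Y,\eta)$ and $A$ be the model of $D$ from Lemma~\ref{lem:model}, and put $B_\xi=\{g:\xi\in g^{-1}A\cap gA\}$ for $\xi\in Y$. By Fatou's lemma, $B_\xi$ has upper density at least $\delta(D)$ along $(F_n)$ for a set of $\xi$ of positive measure. Choose such a point outside all null sets of the form $g^{-1}A\cap hA$. For $g,h\in B_\xi$, we then have
$$
\mu(D\cap ghD)=\eta(g^{-1}A\cap hA)>0,
$$
and hence $gh\in DD^{-1}$.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{exam}\label{ex:quaternion}
For $r=2^n$, we have $\ms(Q_8^n,r)\leq r^{-3}$. Thus no constant multiple of the abelian bound $r^{-2}$ holds for all finite groups. The case $n=1$ appears in \cite[Section~4]{BP}.
\end{exam}

\begin{proof}
Color $Q_8$ by $\{1,i,j,k\}$ and its complement, and give $Q_8^n$ the product coloring. In each coordinate, $yx^{-1}y=(yx^{-1})^2x$ equals $x$ if $x=\pm y$ and equals $-x$ otherwise. Hence $x$ and $yx^{-1}y$ have the same color only when $x=\pm y$ in every coordinate. For fixed $y$, these $2^n$ points have distinct colors. A monochromatic symmetric set therefore has at most one element, and its measure is at most $8^{-n}=r^{-3}$.
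\end{proof}

Alon~\cite{Alon} asked whether a family of graphs on $n$ labeled vertices must have density $o(1)$ if no two of its members have a complete graph as their symmetric difference. The question arises from the density polynomial Hales--Jewett conjecture.

\begin{exam}\label{ex:graphs}
A positive answer to Question~\ref{ques:austin}, even for nilpotent groups of class two and exponent four, implies a positive answer to Alon's question.
\end{exam}

\begin{proof}
Identify graphs with vectors in $\F_2^{\binom n2}$, and give $G=\F_2^n\times\F_2^{\binom n2}$ the product
$$
(v,w)(v',w')=\bigl(v+v',\ w+w'+(v_iv_j')_{i<j}\bigr).
$$
Then $(v,w)^2=(0,K(v))$, where $K(v)$ is the complete graph on the support of $v$. For a family $\mathcal G$ as in Alon's question, put
$$
A=\F_2^n\times\mathcal G,\qquad E=\{(x,y):x^{-1}y\in A\}.
$$
The set $E$ has the same density as $\mathcal G$. A na\"\i ve corner in $E$ gives $x^{-1}g^{-1}y,\,x^{-1}gy\in A$. For $g=(v,w)$, these two elements differ by the central element $(0,K(v))$. Hence $K(v)=0$, so $v$ has at most one nonzero coordinate. The na\"\i ve corners in $E$ therefore have measure at most $(n+1)2^{-n}$, and a positive answer to Question~\ref{ques:austin} forces the density of $\mathcal G$ to tend to zero.
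\end{proof}

\begin{thebibliography}{99}

\bibitem{Alon} N. Alon, \emph{Graph-codes}, European J. Combin. \textbf{116} (2024), 103880.

\bibitem{AustinAS} T. Austin, \emph{Ajtai--Szemer\'edi theorems over quasirandom groups}, in: Recent Trends in Combinatorics, Springer, 2016; arXiv:1503.08746.

\bibitem{AustinAm} T. Austin, \emph{Non-conventional ergodic averages for several commuting actions of an amenable group}, J. Anal. Math. \textbf{130} (2016), 243--274.

\bibitem{BP} T. Banakh and I. Protasov, \emph{Symmetry and colorings: some results and open problems}, arXiv:0901.3356.

\bibitem{Bergelson} V. Bergelson, \emph{Sets of recurrence of $\Z^m$-actions and properties of sets of differences in $\Z^m$}, J. London Math. Soc. (2) \textbf{31} (1985), 295--304.

\bibitem{BH} V. Bergelson and N. Hindman, \emph{Some topological semicommutative van der Waerden type theorems and their combinatorial consequences}, J. London Math. Soc. (2) \textbf{45} (1992), 385--403.

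\bibitem{BL1996} V. Bergelson and A. Leibman, \emph{Polynomial extensions of van der Waerden's and Szemer\'edi's theorems}, J. Amer. Math. Soc. \textbf{9} (1996), 725--753.

\bibitem{BL2003} V. Bergelson and A. Leibman, \emph{Topological multiple recurrence for polynomial configurations in nilpotent groups}, Adv. Math. \textbf{175} (2003), 271--296.

\bibitem{BMZ} V. Bergelson, R. McCutcheon and Q. Zhang, \emph{A Roth theorem for amenable groups}, Amer. J. Math. \textbf{119} (1997), 1173--1211.

\bibitem{BRM} V. Bergelson and S. Rodr\'iguez-Mart\'in, \emph{Product sets in sets of returns and positivity of symmetric ergodic averages}, arXiv:2608.02873.

\bibitem{BT} V. Bergelson and T. Tao, \emph{Multiple recurrence in quasirandom groups}, Geom. Funct. Anal. \textbf{24} (2014), 1--48.

\bibitem{BHR} A. Bhangale, P. Harsha and S. Roy, \emph{Mixing of 3-term progressions in quasirandom groups}, in: 13th Innovations in Theoretical Computer Science Conference, 2022.

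\bibitem{FGR} P. Frankl, R. L. Graham and V. R\"odl, \emph{Quantitative theorems for regular systems of equations}, J. Combin. Theory Ser. A \textbf{47} (1988), 246--261.

\bibitem{FW} H. Furstenberg and B. Weiss, \emph{Topological dynamics and combinatorial number theory}, J. Anal. Math. \textbf{34} (1978), 61--85.

\bibitem{Gowers} W. T. Gowers, \emph{Hypergraph regularity and the multidimensional Szemer\'edi theorem}, Ann. of Math. (2) \textbf{166} (2007), 897--946.

\bibitem{Gryshko} Y. Gryshko, \emph{Monochrome symmetric subsets in 2-colorings of groups}, Electron. J. Combin. \textbf{10} (2003), R28.

\bibitem{Leibman} A. Leibman, \emph{Multiple recurrence theorem for measure preserving actions of a nilpotent group}, Geom. Funct. Anal. \textbf{8} (1998), 853--931.

\bibitem{Luo} X. Luo, \emph{Antidiagonal and square averages for amenable groups}, arXiv preprint, November 2026.

\bibitem{NRS} B. Nagle, V. R\"odl and M. Schacht, \emph{The counting lemma for regular $k$-uniform hypergraphs}, Random Structures Algorithms \textbf{28} (2006), 113--179.

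\bibitem{Peluse} S. Peluse, \emph{Mixing for three-term progressions in finite simple groups}, Math. Proc. Cambridge Philos. Soc. \textbf{165} (2018), 279--286.

\bibitem{RS} V. R\"odl and J. Skokan, \emph{Applications of the regularity lemma for uniform hypergraphs}, Random Structures Algorithms \textbf{28} (2006), 180--194.

\bibitem{Sanders} T. Sanders, \emph{Schur's colouring theorem for non-commuting pairs}, arXiv:1901.01738.

\bibitem{Solymosi} J. Solymosi, \emph{Roth-type theorems in finite groups}, European J. Combin. \textbf{34} (2013), 1454--1458.

\bibitem{TaoRem} T. Tao, \emph{A variant of the hypergraph removal lemma}, J. Combin. Theory Ser. A \textbf{113} (2006), 1257--1280.

\bibitem{TaoMix} T. Tao, \emph{Mixing for progressions in nonabelian groups}, Forum Math. Sigma \textbf{1} (2013), e2.

\bibitem{Walters} M. Walters, \emph{Combinatorial proofs of the polynomial van der Waerden theorem and the polynomial Hales--Jewett theorem}, J. London Math. Soc. (2) \textbf{61} (2000), 1--12.

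\end{thebibliography}

\end{document}
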